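\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[margin=1in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}
\setlist[enumerate]{label=$\mathrm{(\alph*)}$,leftmargin=8mm}

\def\C{\mathbb C}\def\N{\mathbb N}\def\Z{\mathbb Z}\def\bT{\mathbb T}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cH{\mathcal H}
\def\cM{\mathcal M}\def\cO{\mathcal O}\def\cP{\mathcal P}\def\cQ{\mathcal Q}
\def\cR{\mathcal R}\def\cZ{\mathcal Z}\def\KP{\mathcal{KP}}
\def\hC{\widehat{\mathcal C}}\def\sE{\mathscr E}\def\sL{\mathscr L}
\def\F{\mathsf F}\def\G{\mathsf G}\def\g{\mathfrak g}\def\n{\mathfrak n}
\def\w{\mathbf w}\def\la{\langle}\def\ra{\rangle}\def\nil{\mathrm{nil}}
\def\bd{\overline\Delta}\def\bn{\overline\nabla}\def\Gr{\mathrm{Gr}}
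\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\HOM}{HOM}
\DeclareMathOperator{\RHom}{RHom}\DeclareMathOperator{\RHOM}{RHOM}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Pro}{Pro}

\begin{document}

\title{Quiver Hecke algebras and Hall categories of Dynkin quivers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The quantum loop algebra of a Dynkin quiver has two half categorifications. One uses modules over the affine quiver Hecke algebra. The other is the preprojective Hall category of coherent sheaves. We prove that they are monoidally equivalent on their common part, which exhausts the Hall category up to twists by a line bundle. This solves a problem of Shan, Varagnolo and Vasserot, who obtained a weakly monoidal equivalence in type $A_1$. The main tool is the duality functor for Coulomb branches of Cautis and Vasserot.
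\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $Q=(I,E)$ be a quiver of type $ADE$ and let $\n$ be the positive part of the corresponding simple Lie algebra. The quantum loop algebra of $Q$ has a Kac--Moody half and a Drinfeld half, and both contain a quantization of $U(\n[t])$. The first half is categorified by the quiver Hecke algebra $R$ of the affine quiver. The second is categorified by the preprojective Hall category of $Q$. The problem of identifying these categorifications was raised by Shan, Varagnolo and Vasserot \cite{SVV}, who treated type $A_1$. We solve it for all $Q$ in the following form.

\begin{Theorem}[cf. Cor. \ref{cor:product}, Prop. \ref{prop:glue}, Prop. \ref{prop:derived}, Prop. \ref{prop:final}]\label{thm:main}
There is a fully faithful, graded, monoidal, triangulated functor
\begin{equation}\label{eq:main}
\G: D^b(\hC_0)\to\cH
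\end{equation}
with the following properties.
\begin{enumerate}
\item It sends $\Delta(\alpha_i+n\delta)$ to a grading shift of $\sE_{i,n}$. Its essential image $\cH^+$ is the graded thick subcategory generated by the products of the $\sE_{i,n}$ with $n\ge 0$.
\item For every $X\in\cH$ we have $X\otimes\sL^N\in\cH^+$ when $N\gg0$.
\item The Hall product is t-exact for the Koszul-perverse t-structure on $\cH^\nil$, and $\G$ restricts to a monoidal equivalence between $\cC_0$ and a Serre subcategory $\cP^+$ of the heart $\cP$.
\end{enumerate}
\end{Theorem}

Here $\hC_0$ is the category of finitely generated graded $R$-modules whose simple subquotients are labelled by root partitions made of roots of $\n[t]$. Its subcategory of finite dimensional modules is $\cC_0$, and $\Delta(\rho)$ is the standard module of a real root $\rho$.

On the right of \eqref{eq:main} we have $\cH=\bigoplus_\beta\Coh^{\C^\times}(\cM_\beta)$, where $\cM_\beta$ is the derived stack of $\C Q[t]$-modules of dimension $\beta$ and $\Coh$ is the bounded derived category. This is the preprojective Hall category in its Koszul dual form. Namely, linear Koszul duality trades the variable $t$ for the moment map equations, and it matches the Hall products up to regrading and line bundle twists, see \cite{MR,Pa}. We use the form $\cH$ throughout. The subcategory $\cH^\nil$ consists of the complexes supported where $t$ is nilpotent, $\sL$ is a shifted determinant line bundle, and $\sE_{i,n}$ is the object $\sL^n$ on $\cM_{\alpha_i}$.

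\subsection{Construction of the functor $\G$}

A monoidal functor out of $R$-modules is normally built from a duality datum, that is, from one real simple object for each node of the affine quiver \cite{KKK}. The category $\cH$ has no room for such a datum, because the simple root $\alpha_0=\delta-\theta$ is not a weight of the Drinfeld half. Cautis and Vasserot \cite{CV} produced the missing object in the Coulomb category $\KP$ of \cite{CW2}. That category is rigid, and they attach to $\alpha_0$ the dual of an object of weight $\theta-\delta$. They prove that the resulting duality functor $\F$ is exact and sends simples to simples or zero.

We use $\KP$ as a rigid category containing both sides of \eqref{eq:main}. It depends on a dimension vector $\alpha$, and for each $\alpha$ we have exact monoidal functors
\[
\cC_0\xrightarrow{\ \F\ }\KP\xleftarrow{\ \Psi\ }\cP^+ .
\]
We show that, in degrees which are small compared to $\alpha$, both functors are fully faithful and their images are closed under subquotients. For $\Psi$ this comes from the canonical free resolution of a torsion $\C[t]$-module. For $\F$ it comes from the poles of renormalized $r$-matrices. Each of $\cC_0$ and $\cP^+$ is generated under subquotients by products of Drinfeld generators, so the two images coincide. It remains to let $\alpha$ go to infinity and to pass to derived categories.

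\subsection{Dual canonical basis and related work}

By \cite{Ro,VV1}, the self-dual simple $R$-modules give the dual canonical basis. Theorem \ref{thm:main} therefore has the following consequence.

\begin{Corollary}
Up to powers of $q$, the classes of the simple objects of $\cP^+$ form the dual canonical basis of the quantum coordinate ring attached to $\n[t]$. Every simple object of $\cP$ is the twist of one of these by a power of $\sL$.
\end{Corollary}

The closest earlier result is that of \cite{SVV}. It identifies a category of modules over the quiver Hecke algebra of type $A_1^{(1)}$ with a category of perverse coherent sheaves on the nilpotent cones of type $A$, and shows that this equivalence is weakly monoidal. For other Dynkin quivers the comparison was known, as far as we are aware, only in K-theory \cite{VV2,NT}. The results of \cite{CV} concern Coulomb categories and are an essential input here.

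Several other ideas are borrowed. In type $A_1$ the functor $\Psi$ is the pullback from the nilpotent cone to the affine Grassmannian used by Finkelberg and Fujita \cite{FF}, and extending it to other quivers is suggested in \cite[\S1.2]{CV}. The t-structure on $\cH^\nil$ is modelled on that of \cite{CW2}. Lemma \ref{lem:head} is a variant of the theory of normal sequences of \cite{KK}. The first step of Proposition \ref{prop:derived} is an analogue of a theorem of Achar \cite{Ac}.

\subsection{Structure of paper}

\begin{itemize}[leftmargin=8mm]
\item \S\ref{sec:KLR} recalls standard modules and shows that $\cC_0$ is generated by words.
\item \S\ref{sec:Hall} introduces the Hall category and its t-structure.
\item \S\ref{sec:Coulomb} recalls the duality functor $\F$ and constructs $\Psi$.
\item \S\ref{sec:G} constructs $\G$ in bounded degree and shows that it is an equivalence there.
\item \S\ref{sec:more} removes the bound and treats the derived categories.
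\end{itemize}

Triangulated categories are regarded as stable $\infty$-categories. The grading shift is $\{1\}$. We write $X\doteq Y$ if $X\cong Y\{k\}$ for some $k$, and $\HOM$ for the sum of the Hom spaces over all grading shifts. Functors on sheaves are derived.

\section{Affine quiver Hecke algebras}\label{sec:KLR}

In this section we collect what we need about $R$. We use the conventions of \cite[\S2]{CV}, and $R$ is the symmetric quiver Hecke algebra over $\C$ chosen in \cite[\S4]{CV}.

\subsection{Simple and standard modules}

Let $\Phi^+$ be the set of positive roots of $Q$. For $N\ge0$ put
\[
\Gamma_N=\{\beta+n\delta\,;\,\beta\in\Phi^+,\ n\ge N\hgt(\beta)\}.
\]
Choose a basis $f_1,f_2,\dots$ of linear forms on the affine root space with $f_1(\beta+n\delta)=\hgt(\beta)$. Order the positive affine roots $\rho$ lexicographically by the vector $(f_j(\rho)/|\rho|)_j$, where $|\rho|$ is the affine height. This order is convex, each $\Gamma_N$ is an interval, and $\Gamma_0$ is the set of roots greater than $\delta$.

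Let $\Pi_N(\nu)$ be the set of root partitions $\pi=(\rho_1\ge\dots\ge\rho_r)$ of $\nu$ with all parts in $\Gamma_N$. It is a lower set for the bilexicographic order on all root partitions. We write $M_z$ for the affinization of a module $M$ and $\Lambda(M,M')$ for the degree of the renormalized $r$-matrix $M\circ M'\to M'\circ M$. The next statement is taken from \cite{Kl,Mc,KM}.

\begin{Proposition}\label{prop:standard}
Let $\pi=(\rho_1\ge\dots\ge\rho_r)\in\Pi_0(\nu)$.
\begin{enumerate}
\item The cuspidal modules $L(\rho_a)$ are real. The module $\bd(\pi)\doteq L(\rho_1)\circ\dots\circ L(\rho_r)$ has a simple self-dual head $L(\pi)$, and its other composition factors are shifts of $L(\sigma)$ with $\sigma<\pi$. Its dual $\bn(\pi)$ is a shift of the reversed product.
\item The projective cover of any simple module $L(\sigma)$ has a finite filtration with top $\Delta(\sigma)$ whose other layers are shifts of $\Delta(\sigma')$ with $\sigma'>\sigma$. All higher Ext groups from $\Delta(\sigma)$ to shifts of $\bn(\pi)$ vanish.
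\item We have $\Delta(\rho_a)\cong L(\rho_a)_{z_a}$, and $\Delta(\rho_1)\circ\dots\circ\Delta(\rho_r)$ is a direct sum of shifts of $\Delta(\pi)$. The endomorphism ring $B_\pi$ of $\Delta(\pi)$ is the ring of polynomials in $z_1,\dots,z_r$ which are symmetric in the variables of equal roots. The module $\Delta(\pi)$ is free over $B_\pi$, with fibre $\bd(\pi)$ at the origin.
\item If $(\rho',\rho'')$ is a real minimal pair for a real root $\rho$, then both $r$-matrices between $L(\rho')$ and $L(\rho'')$ have degree one, and the cokernel of $L(\rho')\circ L(\rho'')\to L(\rho'')\circ L(\rho')$ is a shift of $L(\rho)$.
\end{enumerate}
\end{Proposition}

Write $\pi=(\rho^m,\pi')$, where $\rho=\rho_1$ and the parts of $\pi'$ are less than $\rho$. If $K$ is a simple module whose root partition has all parts less than $\rho$, then the pair $(L(\rho^m),K)$ is unmixed. So by \cite[\S2]{KKOP} we have
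\begin{equation}\label{eq:unmixed}
\Lambda(L(\rho^m),K)=-m(\rho,\operatorname{wt}K).
\end{equation}
Since $L(\rho)$ is real, \cite[Prop. A.6]{CV} then gives
\begin{equation}\label{eq:Lambda}
\Lambda(L(\rho),L(\pi))=\sum_a\Lambda(L(\rho),L(\rho_a)),\qquad
\Lambda(L(\rho),L(\rho_a))=-(\rho,\rho_a)+2\delta_{\rho,\rho_a}.
\end{equation}

\begin{Lemma}\label{lem:ext}
Let $M$ be a non-split extension with head $L(\pi)$ and socle a shift of $L(\sigma)$, where $\pi,\sigma\in\Pi_0(\nu)$.
\begin{enumerate}
\item If $\sigma\ne\pi$, then $M$ is a quotient of $\bd(\pi)$ or a submodule of a shift of $\bn(\sigma)$.
\item If $\sigma=\pi$, let $\eta$ be an endomorphism of $M$ mapping the head onto the socle. There are a surjection $f:\Delta(\pi)\to M$ and a nonzero homogeneous derivation $\partial:B_\pi\to\C$ at the origin such that $fb=(b(0)+\partial(b)\eta)f$ for all $b\in B_\pi$.
\end{enumerate}
\end{Lemma}

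\begin{proof}
Let $P(\pi)$ be the projective cover of $L(\pi)$. By Proposition \ref{prop:standard}(b), the functors $\HOM(\Delta(\pi),-)$ and $\HOM(P(\pi),-)$ agree on modules with no composition factor $L(\sigma')$, $\sigma'>\pi$. So if $\sigma\not>\pi$ there is a surjection $f:\Delta(\pi)\to M$, and $\HOM(\Delta(\pi),M)=fB_\pi$ has dimension $1+\delta_{\sigma,\pi}$. This gives (b). If $\sigma\not\ge\pi$ it shows that $f$ factors through $\bd(\pi)$. If $\sigma>\pi$ we apply this to the dual of $M$.
\end{proof}

\subsection{The categories $\cC_N$}

Let $\hC_N$ be the category of finitely generated graded modules whose simple subquotients are shifts of $L(\pi)$ with $\pi\in\bigcup_\nu\Pi_N(\nu)$. Let $\cC_N\subset\hC_N$ consist of the finite dimensional modules. Both are monoidal by the Mackey formula. The part of $\hC_N$ of weight $\nu$ is the module category of a quotient $A_N(\nu)$ of $R(\nu)$. A module of weight $\beta+n\delta$ is said to have \emph{degree} $\beta$.

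A module $M$ lies in $\hC_0$ if and only if $e(\nu',\nu'')M\neq0$ implies $\nu''\in\N\Gamma_0$. So $\hC_0$ is the same for all convex orders in which $\Gamma_0$ is the set of roots greater than $\delta$, including the order used in \cite{CV}. The same holds for $L(\alpha_i+n\delta)$, which up to shift is the only simple module of its weight in $\cC_0$.

\begin{Lemma}\label{lem:full}
The functors $D^b(\cC_N)\to D^b(\hC_N)\to D^b(\hC_0)$ are fully faithful. Each algebra $A_N(\nu)$ has finite global dimension.
\end{Lemma}

\begin{proof}
A finite dimensional submodule of a module in $\hC_N$ embeds into a finite dimensional quotient, obtained by cutting off the high degrees. So the first functor is fully faithful.

By Proposition \ref{prop:standard}(b), the module $\Delta(\sigma)$ has a finite resolution by sums of shifts of $P(\sigma')$ with $\sigma'\ge\sigma$. Hence $\Ext^*_R(\Delta(\sigma),M)=0$ if $\sigma\notin\Pi_N(\nu)$ and $M\in\hC_N$. Reordering a standard filtration of $R(\nu)$, we see that the kernel of $R(\nu)\to A_N(\nu)$ is filtered by such modules $\Delta(\sigma)$, while $A_N(\nu)$ is filtered by shifts of $\Delta(\pi)$ with $\pi\in\Pi_N(\nu)$. So $\Ext_R^{>0}(A_N(\nu),M)=0$, and the Ext groups in $\hC_N$ are those over $R$. Finally, $\bd(\pi)$ has a Koszul resolution by copies of $\Delta(\pi)$, so each $L(\pi)$ has finite projective dimension by induction on $\pi$.
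\end{proof}

\subsection{Generation by words}

A \emph{word} is a sequence $\w=((i_1,n_1),\dots,(i_m,n_m))$ in $I\times\Z$. We write $\w\ge N$ if all $n_a\ge N$. For $\w\ge0$ put
\[
\Delta_\w=\Delta(\alpha_{i_1}+n_1\delta)\circ\dots\circ\Delta(\alpha_{i_m}+n_m\delta),\qquad
\Delta_\w^{(k)}=\Delta_\w/(z_1^k,\dots,z_m^k).
\]

\begin{Proposition}\label{prop:words}
Every module in $\cC_N$ is a subquotient of a finite sum of shifts of modules $\Delta_\w^{(k)}$ with $\w\ge N$. The modules $\Delta_\w$ with $\w\geq 0$ generate $D^b(\hC_0)$ as a graded thick subcategory.
\end{Proposition}

\begin{proof}
Let $\rho=\beta+n\delta\in\Gamma_N$ with $\beta$ not simple. Then $\rho$ is a sum of two roots of $\Gamma_N$, so it has a minimal pair $(\rho',\rho'')$ in $\Gamma_N$. The two renormalized $R$-matrices between $L(\rho')_{z'}$ and $L(\rho'')_{z''}$ compose to a nonzero multiple of $z'-z''$. Hence each is injective, with cokernel the affinization of the cokernel of the $r$-matrix. Omitting shifts, we get an exact sequence
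\begin{equation}\label{eq:pair}
0\to\Delta(\rho')\circ\Delta(\rho'')\to\Delta(\rho'')\circ\Delta(\rho')\to\Delta(\rho)\to0.
\end{equation}
By induction on $\hgt(\beta)$, all standard modules of $\hC_0$ lie in the thick subcategory generated by the $\Delta_\w$. With Lemma \ref{lem:full} this gives the second claim.

For $\pi\in\Pi_N(\nu)$ let $W(\pi)=\Delta(\rho_r)\circ\dots\circ\Delta(\rho_1)$ be the reversed product. By \eqref{eq:pair} it is a quotient of a shift of some $\Delta_\w$ with $\w\ge N$. The $R$-matrices between affinizations are injective, so $\Delta(\pi)$ embeds into a shift of $W(\pi)$. Moreover $W(\pi)$ has a descending filtration whose layers are copies of $\bn(\pi)$ in degrees tending to infinity. So $\Ext^1(\Delta(\sigma),W(\pi))=0$ in all degrees.

A module in $\cC_N$ is a quotient of a projective $P\in\hC_N$. Choose a filtration $P=P_0\supset P_1\supset\cdots\supset0$ with $P_j/P_{j+1}\doteq\Delta(\pi_j)$. Each map $P_j\to\Delta(\pi_j)\hookrightarrow W(\pi_j)$ extends to $P$, and the sum of these extensions is injective. So our module is a subquotient of a sum of shifts of modules $\Delta_\w$ with $\w\ge N$. As it is finite dimensional, we may replace $\Delta_\w$ by $\Delta_\w^{(k)}$ for $k\gg0$.
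\end{proof}

\section{The Hall category}\label{sec:Hall}

In this section we define $\cH$, construct the t-structure on $\cH^\nil$ and compute the classes of words.

\subsection{Moduli and convolution}\label{sec:moduli}

For $\beta\in\N I$ put $G_\beta=\prod_iGL_{\beta_i}$. Let $\g_\beta$ be its Lie algebra and $N_\beta$ the space of representations of $Q$ of dimension $\beta$. Then $\cM_\beta$ is the derived zero locus of $(x,t)\mapsto[t,x]$ in $(N_\beta\times\g_\beta)/G_\beta$. Put $\cB_\beta=\g_\beta/G_\beta$ and $Z_\beta=\C[\g_\beta]^{G_\beta}$, and let $T=\bigoplus_iT_i$ be the tautological bundle.

For $I$-graded modules with an action of $t$, we write $\Hom_E(A,A')=\bigoplus_{i\to j}\Hom(A_i,A'_j)$ for the $t$-linear maps along the arrows. Thus $\cM_\beta$ is the total space over $\cB_\beta$ of the complex $\RHom_E(T,T)=[N_\beta\to N_\beta]$.

As in \cite[\S3.1]{CV}, a two-dimensional torus $\bT$ acts, with loop shift $\{1\}$ and scaling shift $\la1\ra$, in such a way that
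\[
t:T\to T\{2\},\qquad x:T_i\to T_j\la1\ra\{-1\}.
\]
Let $\cM_{\beta,\gamma}$ be the stack of exact sequences $0\to T''\to T\to T'\to0$ with $T'$, $T''$ of dimensions $\beta$, $\gamma$. In the diagram $\cM_\beta\times\cM_\gamma\leftarrow\cM_{\beta,\gamma}\to\cM_{\beta+\gamma}$ the left map is quasi-smooth and the right map is proper. Pullback and pushforward make $\bigoplus_\beta\Coh^\bT(\cM_\beta)$ monoidal, see \cite{PS,VV2}. We twist this product by $\{-\sum_{i\to j}\beta_i\gamma_j\}$, to agree with \cite[\S5.2]{CV}, and denote it by $*$.

The scaling action is only a bookkeeping device. Since $Q$ is a tree, there are integers $h_i$ with $h_i=h_j+1$ for each arrow $i\to j$. The cocharacter with weight $h_i$ on $T_i$ and weight one on $\la1\ra$ acts trivially on $\cM_\beta$. It splits $\Coh^\bT(\cM_\beta)$ into summands which are permuted simply transitively by the powers of the Koszul shift $[1]\la-1\ra$. We identify $\cH_\beta=\Coh^{\C^\times}(\cM_\beta)$, where $\C^\times$ is the loop torus, with the summand of weight zero. Put
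\[
\sL=\bigotimes_i\det(T_i)[h_i\beta_i]\la-h_i\beta_i\ra,\qquad \sE_{i,n}=\sL^n|_{\cM_{\alpha_i}},\qquad
\sE_\w=\sE_{i_1,n_1}*\dots*\sE_{i_m,n_m}.
\]
Tensoring with $\sL$ commutes with $*$, so it raises all the $n_a$ by one. Replacing each factor of $\sE_\w$ by its restriction to $t^k=0$ defines $\sE_\w^{(k)}\in\cH^\nil$.

The additive group acts on $\cM_\beta$ by $t\mapsto t+z$, compatibly with $*$. For $X\in\cH^\nil$ let $X_z$ be the family of its translates, a complex on $\cM_\beta\times\mathbb A^1$. Let $X_z/z^k\in\cH^\nil$ be the pushforward of its restriction to $z^k=0$.

\subsection{The Koszul-perverse t-structure}

Let $\Coh^\bT_\nil(\cB_\beta)$ be the category of complexes set-theoretically supported on the nilpotent cone $\mathcal N$. Its part of scaling weight zero has the middle perverse t-structure of \cite{AB}, whose heart has finite length. We normalize it so that $\cO_{\mathcal N}$ is perverse. We extend it to all scaling weights by requiring $[1]\la-1\ra$ to be t-exact.

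A \emph{Koszul twist} is the tensor product with $V[k]\la-k\ra$, where $V$ is a vector bundle of scaling weight zero on the base, here $\cB_\beta$ or its completion along $\mathcal N$. Koszul twists are t-exact.

Let $\iota:\cM_\beta\to(N_\beta\times\g_\beta)/G_\beta$ be the inclusion, let $\sigma$ be the zero section over $\cB_\beta$, and put $\omega=\sigma^*\iota_*$.

\begin{Proposition}\label{prop:t}
There is a bounded t-structure on $\Coh_\nil^\bT(\cM_\beta)$ for which $\omega$ is t-exact. The functor $\omega$ is conservative and has a t-exact left adjoint $\omega^L$. The heart has finite length.
\end{Proposition}

\begin{proof}
Let $\varpi:(N_\beta\times\g_\beta)/G_\beta\to\cB_\beta$ be the projection. By the graded Nakayama lemma $\sigma^*$ is conservative, and any coherent complex $K$ on the source of $\varpi$ has a finite filtration by the pullbacks of the scaling weight components of $\sigma^*K$. For $F,F'$ perverse of scaling weight zero we have
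\[
\RHom(\varpi^*F[k]\la-k\ra,\varpi^*F'[l]\la-l\ra)=\RHom(F,F'\otimes\Sym^{k-l}N_\beta^\vee)[l-k].
\]
This vanishes if $k<l$ and lies in degrees $\ge k-l$ otherwise. So the weight components form a semiorthogonal decomposition, and their t-structures glue to one whose heart is the extension closure of the objects $\varpi^*F[k]\la-k\ra$. The functor $\sigma^*$ is t-exact for it.

The algebra $\iota_*\cO$ is a Koszul complex, filtered by the $\Lambda^aN_\beta^\vee[a]\la-a\ra$ up to loop shifts. Tensoring with it is thus a t-exact monad. Its modules inherit a t-structure for which $\iota_*$ is t-exact.

With $e=\dim N_\beta$ we have $\omega^L(F)\doteq\iota^*\sigma_*(F\otimes\det N_\beta[-e]\la e\ra)$. So $\omega\omega^L(F)$ is filtered by Koszul twists of $F$, and $\omega^L$ is t-exact. The last claim holds because $\omega$ is exact and conservative on the heart.
\end{proof}

We denote by $\cP=\bigoplus_\beta\cP_\beta\subset\cH^\nil$ the weight zero part of the heart. It is stable under tensoring with $\sL^{\pm1}$.

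\subsection{Classes of words}

The K-theory of $\cB_\beta$ is the ring of Laurent polynomials in the Chern roots $u_a$ of $T$ which are symmetric in the variables of each colour. We set the scaling character equal to one.

\begin{Lemma}\label{lem:rank}
The classes $[\omega\sE_\w^{(1)}]$, for the words $\w\ge0$ of weight $\nu$, span a $\Z[q^{\pm1}]$-module of rank at least $|\Pi_0(\nu)|$.
\end{Lemma}

\begin{proof}
We have $[\sE^{(1)}_\w]=(1-q^2)^m[\sE_\w]$. We compute $[\omega\sE_\w]$ by localization on the flag variety. A pair $a<b$ contributes the factor
\[
\frac{1-q^2u_b/u_a}{1-u_b/u_a}\ \text{ if }i_a=i_b,\qquad
1-q^{-1}u_b/u_a\ \text{ if }i_b\to i_a,\qquad
1-qu_a/u_b\ \text{ if }i_a\to i_b.
\]
These come from the conditions that $t$ preserves the flag, that $x$ preserves the flag, and that $[t,x]=0$. Multiply by the product of $u/(u-u')$ over all pairs of Chern roots $u,u'$ at the head and the tail of an arrow. This factor depends only on the degree. Up to a sign and a power of $q$, the result is
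\begin{equation}\label{eq:shuffle}
\Sym\Big(\prod_au_a^{n_a}\prod_{a<b}\frac{u_a-q^{(\alpha_{i_a},\alpha_{i_b})}u_b}{u_a-u_b}\Big).
\end{equation}
This is the image in the shuffle algebra of a monomial in the Drinfeld generators. The Drinfeld half embeds into the shuffle algebra \cite{NT}, and it is a flat deformation of $U(\n[t,t^{-1}])$ \cite{Be}. At $q=1$ our monomials span $U(\n[t])_\nu$, which has dimension $|\Pi_0(\nu)|$.
\end{proof}

\section{From the Hall category to the Coulomb category}\label{sec:Coulomb}

In this section we fix a strictly dominant dimension vector $\alpha=\sum_ia_i\alpha_i$. Note that there are such vectors with all $a_i$ arbitrarily large.

\subsection{The duality functor}

Let $\cR/G_\cO$ be the derived stack of triples for $(G_\alpha,N_\alpha)$, see \cite[\S3.1]{CV}. It classifies two $\C Q[[t]]$-modules $L,L_0$, locally free of rank $\alpha$, with an isomorphism between them after inverting $t$. We recall from \cite{CW2} and \cite[\S3, \S5.4]{CV} that $\Coh^\bT(\cR/G_\cO)$ has a Koszul-perverse t-structure. Its heart $\KP$ is a rigid monoidal category of finite length with renormalized $r$-matrices. An object lies in $\KP$ if and only if its image under $\omega_\cR=\sigma^*i_{2*}$ is Koszul-perverse on $G_\cO\backslash\Gr$. Here $i_2$ forgets the arrows on $L_0$, and $\sigma$ is the locus where the arrows on $L$ vanish.

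The cocharacter of \S\ref{sec:moduli} also splits $\KP$. From now on $\KP$ denotes the summand of weight zero, which is again rigid. The formal additive group acts on $\cR/G_\cO$ by translating $t$, so $X_z/z^k$ makes sense for $X\in\KP$.

\begin{Theorem}[Cautis--Vasserot]\label{thm:CV}
There is an exact graded monoidal functor $\F$ from finite dimensional graded $R$-modules to $\KP$ such that:
\begin{enumerate}
\item $\F$ sends each simple module to a simple object or to zero;
\item for $n\geq 0$, the object $\F L(\alpha_i+n\delta)$ is, up to shifts, the line bundle $(L_0/L)^n$ on the classical locus where $L\subset L_0$ has colength $\alpha_i$;
\item for $L$ simple, there are $z$-linear isomorphisms $\F(L_z/z^k)\cong(\F L)_z/z^k$.
\end{enumerate}
\end{Theorem}

\begin{proof}
This is \cite[Thm. 1.1, Lem. 7.10, Cor. 4.6]{CV}, apart from the target. There a module of affine height $m$ is sent to a sheaf on the global stack over $(\mathbb A^1)^{(m)}$, supported over the origin.

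If $f\in A[t]$ is monic and equal to $t^m$ modulo nilpotents, then the $f$-adic completion of $A[t]$ is $A[[t]]$, and inverting $f$ in it gives $A(\!(t)\!)$. So the completion of the global stack over the origin is the product of $\cR/G_\cO$ with the completion of $(\mathbb A^1)^{(m)}$. Under these identifications the unit functors of \cite[\S3.2]{CV} are identities. Hence the product $\circ$ there is convolution in the first factor and pushforward along addition of divisors in the second. The pushforward to $\cR/G_\cO$ is therefore monoidal. It is t-exact because it is the identity on simple objects. We compose the functor of \cite{CV} with it.

The object attached to the affine node is defined in \cite[\S6.2]{CV} up to a Koszul shift, and we choose it of weight zero. The isomorphisms in (c) are $z$-linear because $mz$ acts on both sides as the sum of the coordinates.
\end{proof}

\subsection{The functor $\Psi$}

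For $\beta\in\N I$ and $k\ge0$, let $\cQ_\beta^k\subset G_\cO\backslash\Gr$ classify the inclusions of $I$-graded lattices $L\subset t^{-k}L_0$ of colength $\beta+k\alpha$. It is the quotient by $G_\cO$ of the completion of a smooth Quot scheme of $\mathbb A^1$ along its punctual locus. Let $\cZ_\beta^k\to\cQ_\beta^k$ be the total space of the complex
\begin{equation}\label{eq:Z}
\Hom_E(L_0,L_0)\oplus\Hom_E(L,L)\to\Hom_E(L,t^{-k}L_0)
\end{equation}
in degrees $0,1$. The component of $\cR/G_\cO$ labelled by $\beta$ is the colimit of the $\cZ_\beta^k$ along closed immersions. So its category of coherent sheaves is the filtered colimit of theirs.

The stack $\cZ_\beta=\cZ_\beta^0$ classifies inclusions $L\subset L_0$ of $\C Q[[t]]$-modules. Let $j:\cZ_\beta\to\cR/G_\cO$ be the closed immersion. Taking $T=L_0/L$ gives maps
\[
p:\cZ_\beta\to\widehat\cM_\beta,\qquad p_0:\cQ_\beta^0\to\widehat\cB_\beta
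\]
to the completions along the nilpotent loci. Before taking the quotient by $G_\cO$, the map $p_0$ is smooth. For $k=0$, the complex \eqref{eq:Z} maps to $\RHom_E(T,T)$ with fibre $\Hom_E(L_0,L)$, so $p$ is flat. We define
\[
\Psi=j_*p^*[d_\beta]:\cH_\beta^\nil\to\Coh^\bT(\cR/G_\cO),\qquad d_\beta=\tfrac12\sum_i\beta_i(a_i-1).
\]
Half-integer shifts are formal, as in \cite[Rem. 5.1]{CV}.

\begin{Lemma}\label{lem:monoidal}
The functor $\Psi$ is monoidal and commutes with $X\mapsto X_z/z^k$. For $\w\ge0$ we have
\begin{equation}\label{eq:match}
\Psi(\sE_\w^{(k)})\doteq\F(\Delta_\w^{(k)}).
\end{equation}
\end{Lemma}

\begin{proof}
The convolution of objects pushed forward from $\cZ_\beta$ and $\cZ_\gamma$ is computed on the stack of chains $L_2\subset L_1\subset L_0$. Such a chain is an inclusion $L_2\subset L_0$ together with a submodule of $L_0/L_2$. So this stack is $\cZ_{\beta+\gamma}\times_{\cM_{\beta+\gamma}}\cM_{\beta,\gamma}$, and base change gives $\Psi(X)*\Psi(Y)\cong\Psi(X*Y)$. The same description of longer chains gives associativity. The shift $d_\beta$ is additive, and the two products carry the same twist.

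The maps $j$ and $p$ commute with translations, which gives the second claim. Finally, $\cM_{\alpha_i}$ is smooth, so $\cZ_{\alpha_i}$ is classical. Hence \eqref{eq:match} follows from Theorem \ref{thm:CV}(b),(c).
\end{proof}

\begin{Proposition}\label{prop:exact}
The functor $\Psi$ is t-exact.
\end{Proposition}

\begin{proof}
The preimage of $\mathcal N$ in the Quot scheme has dimension $2d_\beta$. The preimage of a nilpotent orbit is either empty or a single $G_\cO$-orbit, whose codimension in the preimage of $\mathcal N$ is that of the nilpotent orbit in $\mathcal N$. Since $p_0$ is smooth, $p_0^*[d_\beta]$ is t-exact, as in \cite{FF}.

Let $X\in\cP_\beta$, and let $P\to T$ be a surjection from a lattice over $\cQ_\beta^0$. Then $\RHom_E(T,P)=V_P[-1]$ for a vector bundle $V_P$ of finite rank, and this complex maps to $\RHom_E(T,T)$. Let $\omega_PX$ be obtained by pulling $X$ back to the total space of $V_P[-1]$ and pushing forward to $\cQ_\beta^0$. By base change,
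\[
\omega_{T[[t]]}X=p_0^*\,\omega X,\qquad \omega_\cR\Psi X=\text{the pushforward of }\omega_{L_0}X[d_\beta].
\]
Here $T[[t]]\to T$ is the canonical surjection. The second equality is obtained by deleting the term $\Hom_E(L,L)$ from \eqref{eq:Z}.

The functions on $V_{P'}[-1]$ form an exterior algebra. Its augmentation filtration induces a finite filtration of $\omega_{P\oplus P'}X$ with layers
\begin{equation}\label{eq:layers}
\omega_PX\otimes\Lambda^aV_{P'}^\vee[a]\la-a\ra ,
\end{equation}
where we display the scaling weights separately. These are Koszul twists of $\omega_PX$. Looking at the last quotient and the first subobject, we see that $\omega_PX$ and $\omega_{P\oplus P'}X$ have the same highest and the same lowest cohomological degree. So the amplitude of $\omega_PX$ does not depend on $P$, and $\omega_\cR\Psi X$ is Koszul-perverse.
\end{proof}

\subsection{A section of $p$}

Suppose that $\beta\le\alpha$. Then $p$ has a $\bT$-equivariant section $s$, which covers a section of $p_0$. It sends $T$ to the direct sum of its canonical resolution
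\[
0\to T[[t]]\xrightarrow{\ t-t_T\ }T[[t]]\to T\to0
\]
and the identity map of $\C[[t]]^{\alpha-\beta}$, on which the arrows act by zero. Here $t_T$ is the action of $t$ on $T$.

\begin{Proposition}\label{prop:section}
Let $\beta\le\alpha$ and $X,X'\in\cP_\beta$.
\begin{enumerate}
\item The functor $\Psi$ is injective on $\Hom(X,X')$ and on $\Ext^1(X,X')$.
\item Suppose that $X'\ne0$ and that there is an epimorphism $\Psi X\to\Psi X'$ whose kernel is an iterated extension of objects of $\Psi(\cP_\beta)$. Then $\Hom(X,X')\ne0$.
\item Every linear relation among classes $[\Psi X]$ also holds among the classes $[\omega X]$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Factor $j_k:\cZ_\beta\to\cZ_\beta^k$ through the restriction of $\cZ^k_\beta$ to $\cQ_\beta^0$. The first map is a base change of the zero section of $U_1[-1]$, where $U_1=\Hom_E(L,t^{-k}L_0/L_0)$. The second is a base change of the regular immersion $\cQ_\beta^0\subset\cQ_\beta^k$, whose normal bundle we call $U_0$. Hence the fibre $K$ of the counit
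\[
s^*j_k^*j_{k*}p^*X\to s^*p^*X=X
\]
has a filtration with layers
\[
X\otimes s^*(\Lambda^aU_0^\vee\otimes\Sym^bU_1^\vee)[a+2b]\la-b\ra,\qquad a+b\ge1.
\]
This layer lies in Koszul-perverse degree $-a-b$. The part with $b\gg0$ lies in very negative degrees for the standard t-structure. So $\Ext^{n}(K,X')=0$ for $n\le0$. Put $h_k=\RHom(s^*j_k^*(-),X')$. We conclude that the map
\begin{equation}\label{eq:hk}
\Ext^n(X,X')\to H^nh_k(j_{k*}p^*X)
\end{equation}
is bijective for $n\le0$ and injective for $n=1$. It factors through $\Ext^n(j_{k*}p^*X,j_{k*}p^*X')$. Taking the colimit over $k$ proves (a).

In (b) the exact triangles involved are defined on some $\cZ_\beta^k$. By \eqref{eq:hk}, the functor $h_k$ sends the kernel to a complex in degrees $\ge0$. So the epimorphism induces an injection on $H^0h_k$, that is, an injection $\Hom(X',X')\to\Hom(X,X')$.

For (c), apply $\omega_\cR$. The pushforward from $\cQ_\beta^0$ is injective in K-theory, since it sends distinct simple perverse sheaves to distinct simple ones. So the relation holds among the $[\omega_{L_0}X]$. By \eqref{eq:layers}, the class $[\omega_{P\oplus P'}X]$ is the product of $[\omega_PX]$ with a polynomial in $\la-1\ra$ with constant term one, and such a polynomial acts injectively. So the relation holds among the $p_0^*[\omega X]$. Now restrict along the section of $p_0$.
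\end{proof}

\begin{Corollary}\label{cor:product}
The product $*$ on $\cH^\nil$ is t-exact.
\end{Corollary}

\begin{proof}
In any given degree and for $\alpha$ large, $\Psi$ is t-exact and conservative. So it detects the heart. It is monoidal, and $\KP$ is closed under products.
\end{proof}

In particular $\sE_\w^{(k)}\in\cP$. We define $\cP^+\subset\cP$ to be the full subcategory of subquotients of finite sums of shifts of the $\sE_\w^{(k)}$ with $\w\ge0$. It is abelian and monoidal.

\section{The functor $\G$ in bounded degree}\label{sec:G}

The goal of this section is to identify $\cC_0$ with $\cP^+$ in the degrees $\beta$ with $2\beta\le\alpha$. We call an exact functor a \emph{closed embedding} if it is fully faithful and its essential image is closed under subquotients.

\subsection{Renormalized $r$-matrices}

We adapt the construction of \cite[\S5]{CW1} to $\cP$. Fix $A\in\cP_\beta$. For $Y,Y'\in\cP_\gamma$ consider the finitely generated graded $\C[w]$-module
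\[
H(Y,Y')=\HOM_{\cM_{\beta+\gamma}\times\mathbb A^1}(A_w*Y,\,Y'*A_w).
\]
The derived fibre at $w=0$ of the corresponding $\RHOM$ is $\RHOM(A*Y,Y'*A)$. It lies in degrees $\ge0$ by Corollary \ref{cor:product}. Hence $H(Y,Y')$ is torsion free, and its reduction modulo $w$ embeds into $\HOM(A*Y,Y'*A)$. An element of $H(Y,Y')[w^{-1}]$ is called \emph{regular} if it lies in $H(Y,Y')$.

Between two $\C Q[t]$-modules on which $t$ has disjoint spectra, $\RHom$ vanishes. So over $w\ne0$ both $A_w*Y$ and $Y*A_w$ are, up to the twist, the pushforward of $A_w\boxtimes Y$ under direct sum. This gives an isomorphism
\[
c_Y\in H(Y,Y)[w^{-1}].
\]
It is natural in $Y$ and satisfies $c_{Y*Y'}=(Y*c_{Y'})(c_Y*Y')$. It is homogeneous of a degree $b(\beta,\gamma)$, which comes from the twist and is bilinear.

Suppose that $A,Y\ne0$. Let $d(A,Y)$ be the integer $d$ for which $w^dc_Y$ is regular with nonzero reduction. This reduction is a nonzero map
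\begin{equation}\label{eq:r}
A*Y\to Y*A\{2d(A,Y)+b(\beta,\gamma)\}.
\end{equation}

\begin{Lemma}\label{lem:regular}\hfill
\begin{enumerate}
\item The element $(w-z)^{d(A,Y)}c_{Y_z/z^k}$ is regular.
\item Let $f:Y\to Y'$ be an epimorphism and $\phi\in H(Y',Y')[w^{-1}]$. If $\phi\circ(A_w*f)$ is regular, then so is $\phi$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The family $A_w*Y_z$ is the translate by $z$ of $A_{w-z}*Y$, and translation commutes with direct sums. This gives (a). Part (b) holds because $A*f$ is an epimorphism, so composition with it is injective modulo $w$.
\end{proof}

\subsection{Simples to simples}

\begin{Lemma}\label{lem:nonzero}
In degrees $\beta\le\alpha$, the functor $\F$ sends non-isomorphic simple modules of $\cC_0$ to non-isomorphic simple objects.
\end{Lemma}

\begin{proof}
The Grothendieck group of $\cC_0$ in weight $\nu$ is free of rank $|\Pi_0(\nu)|$ over $\Z[q^{\pm1}]$. By \eqref{eq:match}, Proposition \ref{prop:section}(c) and Lemma \ref{lem:rank}, its image under $\F$ has at least this rank. So $\F$ is injective on it. Now use Theorem \ref{thm:CV}(a).
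\end{proof}

So $\F$ is faithful in these degrees. It sends real simples to real simples, since a product of nonzero objects of $\KP$ is nonzero. For simple objects $S,S'\in\KP$, one of them real, the $r$-matrix spans $\HOM(S*S',S'*S)$, and its image is the simple head of $S*S'$ \cite[Prop. A.8]{CV}. It follows that
\begin{equation}\label{eq:FLambda}
\Lambda(\F L,\F L')=\Lambda(L,L')
\end{equation}
for simple modules $L,L'\in\cC_0$, one of them real, whose degrees add up to at most $\alpha$.

\begin{Proposition}\label{prop:Psi}
For $\beta\le\alpha$ the functor $\Psi:\cP^+_\beta\to\KP$ is a closed embedding.
\end{Proposition}

\begin{proof}
We first show that $\F L\in\Psi(\cP_\beta)$ for each simple $L=L(\pi)\in\cC_0$ of degree $\beta$. We use induction on $\hgt(\beta)$. Height one is \eqref{eq:match}. In greater height $L$ is, up to shift, the head of a product $L'\circ L''$ of simple modules in $\cC_0$ of smaller degree, with $L'$ real. Indeed, if $\pi$ has several parts we split off the first one, and otherwise we use a minimal pair. By induction $\F L'\cong\Psi X'$ and $\F L''\cong\Psi X''$. Let $X_L$ be the image of the map \eqref{eq:r} for $X'$ and $X''$. Since $\Psi$ is faithful, it sends this map to a nonzero multiple of the $r$-matrix. So $\Psi X_L$ is the head of $\F L'*\F L''$, which is a shift of $\F L$.

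Now let $X\in\cP^+_\beta$ be simple. By \eqref{eq:match}, the composition factors of $\Psi X$ have the form $\F L$ with $L\in\cC_0$, so they lie in $\Psi(\cP_\beta)$. Choose a simple quotient $\Psi X'$ of $\Psi X$. Then $X'$ is simple because $\Psi$ is exact and faithful, and $X\cong X'$ by Proposition \ref{prop:section}(b). So $\Psi X$ is simple. The same argument shows that $\Psi X$ determines $X$. We conclude by Proposition \ref{prop:section}(a) and Lemma \ref{lem:closed}.
\end{proof}

By Proposition \ref{prop:words} and \eqref{eq:match}, the functor $\F$ maps $\cC_0$ into the essential image of $\Psi|_{\cP^+}$ in degrees $\beta\le\alpha$. In these degrees we can therefore define
\[
\G^\alpha=\Psi^{-1}\F:\cC_0\to\cP^+.
\]
This functor is exact and graded. It is monoidal for products of total degree at most $\alpha$, and it commutes with truncated affinizations of simple modules.

\subsection{Extensions between simples}

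Let $\pi=(\rho_1\ge\dots\ge\rho_r)=(\rho^m,\pi')\in\Pi_0(\nu)$ have degree $\beta$, and assume that $2\beta\le\alpha$. The delicate case is that of self-extensions. The next lemma says that a deformation of the first $m$ factors of $\bd(\pi)$ can be read off from the pole of an $R$-matrix.

\begin{Lemma}\label{lem:pole}
Let $M$ and $\partial$ be as in Lemma \ref{lem:ext}(b). If $\G^\alpha M$ is semisimple, then $\partial$ vanishes on the symmetric polynomials in $z_1,\dots,z_m$.
\end{Lemma}

\begin{proof}
Let $2k>0$ be the degree of $\eta$. As $\partial$ is homogeneous, it suffices to show that $\partial(z_1^k+\dots+z_m^k)=0$. Put
\[
A=\G^\alpha L(\rho),\quad Y_a=\G^\alpha L(\rho_a),\quad S=\G^\alpha L(\pi),\quad Y=\G^\alpha M,\quad d_a=d(A,Y_a),
\]
and let $\gamma_a\in\Phi^+$ be the degree of $\rho_a$. By \eqref{eq:FLambda}, the degrees of the maps \eqref{eq:r} for $(A,Y_a)$ and $(A,S)$ are the numbers in \eqref{eq:Lambda}. Since $(\rho,\rho_a)=(\gamma_1,\gamma_a)$, there is a linear form $\ell$ such that
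\begin{equation}\label{eq:d}
d_a=\ell(\gamma_a)+\delta_{\rho,\rho_a},\qquad d:=d(A,S)=\sum_ad_a.
\end{equation}

For $n\gg0$, Lemma \ref{lem:ext}(b) gives an epimorphism onto $Y$ from a shift of
\[
W=(Y_1)_{z_1}/z_1^n*\dots*(Y_r)_{z_r}/z_r^n,
\]
which intertwines $b\in B_\pi$ with $b(0)+\partial(b)\eta$. The function $\operatorname{tr}(t^k|T_i)$ acts on $W$ by $\sum_a\gamma_{a,i}z_a^k$. It acts by zero on the semisimple object $Y$, since it has positive degree. Hence
\begin{equation}\label{eq:centre}
\partial\Big(\sum_a\ell(\gamma_a)z_a^k\Big)=0.
\end{equation}

By Lemma \ref{lem:regular}(a), the element $w^d\prod_a(1-z_a/w)^{d_a}c_W$ is regular. The coefficients of the series $\prod_a(1-z_a/w)^{d_a}$ lie in $B_\pi$. Taking its logarithm, we see that it acts on $Y$ by
\[
1-\kappa\,\eta\,w^{-k},\qquad \kappa=\frac1k\,\partial\Big(\sum_ad_az_a^k\Big).
\]
By the naturality of $c$ and Lemma \ref{lem:regular}(b), the element $w^dc_Y(1-\kappa\eta w^{-k})$ is regular.

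Since $Y$ is a direct sum of shifts of $S$, the element $w^dc_Y$ is regular as well. Moreover $w^dc_Y\eta$ has nonzero reduction, namely the map \eqref{eq:r} for $(A,S)$ placed between the two summands. As $k>0$, this forces $\kappa=0$. The lemma now follows from \eqref{eq:d} and \eqref{eq:centre}.
\end{proof}

\begin{Proposition}\label{prop:bounded}
The functor $\G^\alpha$ is an equivalence in every degree $\beta$ with $2\beta\le\alpha$.
\end{Proposition}

\begin{proof}
The image contains the $\sE_\w^{(k)}$ with $\w\ge0$, so it suffices to prove that $\G^\alpha$ is a closed embedding. We use induction on $\hgt(\beta)$. By Lemmas \ref{lem:nonzero} and \ref{lem:closed}, we must show that $\G^\alpha M$ is not semisimple when $M$ is as in Lemma \ref{lem:ext}. By Proposition \ref{prop:Psi} we can compute heads and socles in $\KP$.

Write $\pi=(\rho^m,\pi')$ and let $M'$ be a nonzero finite dimensional quotient of $\Delta(\pi')$. By induction $\F M'$ has a simple head and $\F(M'^*)$ has a simple socle, where $M'^*$ is the dual module. By \eqref{eq:unmixed} and \eqref{eq:FLambda}, the number $\Lambda(\F L(\rho^m),K)$ is the same for all composition factors $K$ of these objects. So Lemma \ref{lem:head} shows that
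\begin{equation}\label{eq:head}
\F(L(\rho^m)\circ M')\text{ has a simple head and }\F(M'^*\circ L(\rho^m))\text{ has a simple socle}.
\end{equation}
Taking $M'=\bd(\pi')$, we find that $\F\bd(\pi)$ has a simple head and $\F\bn(\pi)$ has a simple socle, for every $\pi$ of degree $\beta$. This settles the case of Lemma \ref{lem:ext}(a).

In the case of Lemma \ref{lem:ext}(b), suppose that $\G^\alpha M$ is semisimple. By Lemma \ref{lem:pole}, the surjection $\Delta(\pi)=\Delta(\rho^m)\circ\Delta(\pi')\to M$ factors through $L(\rho^m)\circ\Delta(\pi')$. So it factors through $L(\rho^m)\circ M'$ for some $M'$ as above. By \eqref{eq:head}, the object $\F M$ has a simple head. It has length two, so we have a contradiction.
\end{proof}

\section{Further properties of $\G$}\label{sec:more}

\subsection{Removing the bound}

Taking $\alpha$ large, we obtain for each $m$ an equivalence $\G^m$ between the parts of $\cC_0$ and $\cP^+$ with $\hgt(\beta)\le m$. It is monoidal for products which stay in this range. We now combine the $\G^m$ by a compactness argument.

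\begin{Lemma}\label{lem:normalize}
After shifting each $\G^m$, $m\ge2$, by a linear function of the weight, these functors induce the same bijection on simple objects wherever they are defined.
\end{Lemma}

\begin{proof}
By Lemma \ref{lem:rank} and Proposition \ref{prop:bounded}, the classes of words span $K(\cP^+)\otimes\mathbb Q(q)$ and satisfy exactly the linear relations of their images \eqref{eq:shuffle}. In K-theory $\G^m$ and $\G^2$ differ on $[\sE^{(1)}_{i,n}]$ by a factor $q^{s_{i,n}}$. This rescaling of the generators extends to a linear automorphism in height two.

Let $i,j$ be adjacent. By \eqref{eq:shuffle}, the span of the two words with letters $(i,n+1),(j,l)$ meets the span of the two words with letters $(i,n),(j,l+1)$ nontrivially. So $s_{i,n+1}+s_{j,l}=s_{i,n}+s_{j,l+1}$. Likewise the span of the two words with letters $(i,n),(i,n+2)$ contains the word $((i,n+1),(i,n+1))$, so $s_{i,n}+s_{i,n+2}=2s_{i,n+1}$. Thus $s_{i,n}$ is the value at $\alpha_i+n\delta$ of a linear form. Shifting by this form preserves the monoidal structure. After the shift all $\G^m$ agree on the classes of words, hence on Grothendieck groups.
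\end{proof}

\begin{Proposition}\label{prop:glue}
There is a graded monoidal equivalence $\G:\cC_0\to\cP^+$ with $\G\Delta_\w^{(k)}\doteq\sE_\w^{(k)}$.
\end{Proposition}

\begin{proof}
For a simple $L\in\cC_0$ and $k\ge1$, let $P_{L,k}$ be the projective cover of $L$ among the objects of $\cC_0$ of Loewy length at most $k$. By Lemma \ref{lem:normalize}, the isomorphism class of $P'_{L,k}=\G^mP_{L,k}$ does not depend on $m$. Let $\mathcal S$ be the strict monoidal category whose objects are the finite sequences of pairs $(L,k)$ and whose morphisms are the maps between the corresponding products of the $P_{L,k}$. Define $\mathcal S'$ in the same way from the $P'_{L,k}$. These categories have countably many objects and finite dimensional graded Hom spaces.

Consider strict monoidal isomorphisms $\mathcal S\cong\mathcal S'$ which are graded and are the identity on objects. They are the solutions of a countable system of polynomial equations in countably many unknowns, namely the matrix entries of the maps on Hom spaces and of their inverses. Each finite subsystem is solved by some $\G^m$. So the equations generate a proper ideal. The residue field of a maximal ideal containing it has countable dimension over $\C$, and hence equals $\C$. Thus the whole system has a solution.

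On both sides, the objects of a given weight and of Loewy length at most $k$ are the modules over the endomorphism algebra of the corresponding projective covers. So our solution extends to an equivalence $\G$, which agrees with it on $\mathcal S$ by the Yoneda lemma. Every object has a presentation by sums of the $P_{L,k}$, and both products are exact. Hence the monoidal structure extends uniquely from $\mathcal S$. The last claim holds because in weight $\alpha_i+n\delta$ both categories consist of the finite dimensional graded $\C[z]$-modules.
\end{proof}

\subsection{Generation of $\cP$}

\begin{Proposition}\label{prop:generation}
We have $\cP=\bigcup_{N\ge0}\cP^+\otimes\sL^{-N}$.
\end{Proposition}

\begin{proof}
We must show that every $X\in\cP_\beta$ is a subquotient of a sum of shifts of objects $\sE_\w^{(k)}$, with $\w$ arbitrary. This is clear if $\hgt(\beta)\le1$, so assume that $\hgt(\beta)\geq 2$. We allow Koszul shifts, which are removed at the end by projecting to weight zero.

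Let $J\subset Z_\beta$ be generated by a homogeneous system of parameters, and write $K/J=K\otimes^L_{Z_\beta}Z_\beta/J$. The adjoint quotient map is flat, so $\cO/J$ is an iterated extension of shifts of $\cO_{\mathcal N}$. It is therefore perverse on $\cB_\beta$.

The counit $\omega^L\omega X\to X$ is an epimorphism, since it splits after applying $\omega$. Let $F$ be a perverse weight component of $\omega X$, and represent it by a bounded complex of equivariant vector bundles $V^\bullet\otimes\cO$. If $J$ acts by zero on $F$, then $F$ is the zeroth perverse cohomology of $F/J$. So $F$ is a subquotient of $V^0\otimes\cO/J$. As $\omega^L$ is exact, it suffices to treat $P/J$, where $P=\omega^L(V\otimes\cO)$. We may assume that the first generator of $J$ is a power $f^l$ of the discriminant $f$ of $t$ acting on $T$.

Over $f\ne0$ the stack of complete flags is a finite \'etale cover of $\cM_\beta$. Its components are quotients of an open subset of a Cartan subalgebra by a torus acting trivially. The pullback of $P$ to each of them is a sum of characters of this torus, with loop and Koszul shifts. So over $f\ne0$ the object $P$ is a direct summand of a finite sum $W$ of shifts of objects $\sE_\w$. Clearing denominators gives maps $P\to W\to P$ whose composition is a power $f^n$.

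Let $J'$ be obtained from $J$ by replacing $f^l$ with $f^{l+n}$. The functor $P\otimes^L_{Z_\beta}-$ from finite dimensional graded $Z_\beta$-modules to the heart is exact. So $P/J$ is, up to shift, the image of $f^n$ on $P/J'$. It is therefore a subquotient of $W/J'$. In the same way $\sE_\w\otimes^L_{\C[z_1,\dots,z_m]}-$ is exact, so $\sE_\w/J'$ lies in the heart and is a quotient of $\sE_\w^{(k)}$ for $k\gg0$.
\end{proof}

\subsection{Derived categories}

\begin{Proposition}\label{prop:derived}
The realization functor $D^b(\cP)\to\cH^\nil$ is an equivalence. The category $\cP^+$ is a Serre subcategory of $\cP$, and $\G$ induces a fully faithful monoidal functor $D^b(\cC_0)\to\cH^\nil$.
\end{Proposition}

\begin{proof}
For the first claim we must show that each class in $\Hom(X,X'[n])$, with $X,X'\in\cP$ and $n>0$, is killed by an epimorphism onto $X$ \cite[3.1.16]{BBD}.

Step 1: The analogous statement for perverse sheaves $F,F'$ on $\cB_\beta$. It suffices to lift a given $\xi:F\to F'[n]$ to the derived category $D$ of perverse sheaves. Choose a homogeneous system of parameters $g_1,\dots,g_r$ of $Z_\beta$ acting by zero on $F$ and $F'$, and put $J_k=(g_1^k,\dots,g_r^k)$. Represent $\xi$ by a map of bounded complexes of vector bundles. Reducing modulo $J_k$ gives a map of complexes of perverse sheaves. So in the factorization
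\[
F\xrightarrow{\ u\ }F/J_1\to F'/J_1[n]\to H^0(F'/J_1)[n]=F'[n]
\]
of $\xi$, the last two maps lift to $D$.

The complex $F/J_k$ has cohomology in degrees $[-r,0]$. The map $F/J_{k+1}\to F/J_k$ is zero on the negative cohomology, on which it acts by products of the $g_j$. So the map $F/J_{r+1}\to F/J_1$ in $D$ vanishes on $\tau^{<0}$ and factors through $H^0=F$. The resulting map $F\to F/J_1$ lifts $u$.

Step 2: The statement for $\cP$. Given $\xi:X\to X'[n]$, choose an epimorphism $F\to\omega X$ killing $\omega\xi$. The adjoint map $\omega^LF\to X$ is an epimorphism killing $\xi$.

Step 3: The remaining claims. By Propositions \ref{prop:words} and \ref{prop:glue} we have $\G(\cC_N)=\cP^+\otimes\sL^N$. So the inclusion $\cP^+\subset\cP^+\otimes\sL^{-N}$ is equivalent to $\cC_N\subset\cC_0$. This is the inclusion of a Serre subcategory, and it preserves Ext groups by Lemma \ref{lem:full}. By Proposition \ref{prop:generation}, the same holds for $\cP^+\subset\cP$. Finally, the realization functor is monoidal. Indeed, the monoidal inclusion $\cP\subset\cH^\nil$ extends to bounded complexes, and the acyclic complexes form a tensor ideal by Corollary \ref{cor:product}.
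\end{proof}

\begin{Proposition}\label{prop:final}
The functor $\G$ extends to a fully faithful graded monoidal functor $D^b(\hC_0)\to\cH$ which satisfies parts (a) and (b) of Theorem \ref{thm:main}.
\end{Proposition}

\begin{proof}
Consider the completion functor $\cH\to\Pro(\cH^\nil)$, $X\mapsto\{X/J\}_J$. It is the pro-left adjoint of the inclusion, so it is oplax monoidal. It is monoidal because $Z_\beta\otimes Z_\gamma$ is finite over $Z_{\beta+\gamma}$. As $Q$ has no oriented cycles, we have $\C[N_\beta\times\g_\beta]^{G_\beta}=Z_\beta$. So the graded Ext groups in $\cH_\beta$ are finitely generated $Z_\beta$-modules, and completion does not change their homogeneous components. Thus the completion functor is fully faithful. The same argument, using the centre of $R(\nu)$, applies to $D^b(\hC_0)\to\Pro(D^b(\cC_0))$.

The functor $\Pro(\G)$ is fully faithful and monoidal. It takes the completion of $\Delta(\alpha_i+n\delta)$ to a shift of the completion of $\sE_{i,n}$, since both are projective covers of the simple object of their weight. So it matches the completions of $\Delta_\w$ and $\sE_\w$. By Proposition \ref{prop:words}, it restricts to an equivalence between $D^b(\hC_0)$ and the graded thick subcategory $\cH^+$ generated by the $\sE_\w$ with $\w\ge0$. This proves (a).

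For (b), let $X\in\cH_\beta$ and write $X_0=X\otimes^L_{Z_\beta}\C$. By Proposition \ref{prop:generation} we may twist $X$ so that the cohomology objects of $X_0$ lie in $\cP^+$. Then $X_0\in\cH^+$. Decomposing $X$ under the scalars of $G_\beta$, we may assume that it has a single weight $\nu$. Put $P=\G(A_0(\nu))$.

The complex $M=\RHOM(P,X)$ has finitely generated cohomology over $Z_\beta$ in each degree, and its reduction $\RHOM(P,X_0)$ is bounded. By Nakayama's lemma $M$ is bounded, so it is an object of $D^b(\hC_0)$. The cone $K$ of the counit $\G M\to X$ is right orthogonal to $P$, and so is $K_0$. But $K_0$ lies in $\cH^+$, whose part of weight $\nu$ is generated by $P$ by Lemma \ref{lem:full}. Hence $K_0=0$. The support of a nonzero equivariant complex contains the origin of $N_\beta\times\g_\beta$, so $K=0$ and $X\in\cH^+$.
\end{proof}

\appendix

\section{Two lemmas on categories of finite length}

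All abelian categories below are $\C$-linear of finite length, with finite dimensional Hom spaces. The first lemma is standard.

\begin{Lemma}\label{lem:closed}
Let $F:\cA\to\cA'$ be an exact linear functor. Suppose that it sends non-isomorphic simple objects to non-isomorphic simple objects, and non-split extensions between simple objects to non-split extensions. Then $F$ is a closed embedding.
\end{Lemma}

\begin{proof}
For simple $X,Y$, the functor $F$ is bijective on $\Hom(X,Y)$ and injective on $\Ext^1(X,Y)$. By the long exact sequences and induction on length, the same holds for all $X,Y$. A simple subobject of $FX$ is isomorphic to some $FS$, and its inclusion lifts to a map $S\to X$. Passing to $X/S$ and using induction, we see that every subobject of $FX$ comes from a subobject of $X$.
\end{proof}

\begin{Lemma}\label{lem:head}
Let $A\in\KP$ be real simple. Let $Y\in\KP$ be such that $\Lambda(A,K)$ is the same for all composition factors $K$ of $Y$. If $Y$ has a simple head, then so does $A*Y$. If $Y$ has a simple socle, then so does $Y*A$.
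\end{Lemma}

\begin{proof}
The right dual ${}^RA$ is real simple, and $\Lambda(A,K)=\Lambda(K,{}^RA)$ for simple $K$ \cite[Prop. A.10]{CV}. Let $S$ be simple. By \cite[Thm. 4.1.1]{KKKO}, in the form \cite[Prop. A.4]{CV}, the object ${}^RA*S$ has a simple socle $S'$, and all its other composition factors $K$ satisfy $\Lambda(A,K)<\Lambda(A,S')$. So every nonzero map $Y\to{}^RA*S$ has image $S'$ and factors through the head of $Y$. By adjunction, every map $A*Y\to S$ factors through $A*\operatorname{hd}(Y)$. This object has a simple head because $A$ is real.

For the second claim we use $\Hom(S,Y*A)=\Hom(S*{}^RA,Y)$. By the same reference, the head of $S*{}^RA$ is the only composition factor on which $\Lambda(A,-)$ is maximal. So every map $S\to Y*A$ lands in $\operatorname{soc}(Y)*A$, which has a simple socle.
\end{proof}

\end{document}
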